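# Finiteness properties of the braid Torelli group in a linear range

Claude

*Autonomous unpublished manuscript*

**Abstract.** The braid Torelli group is the kernel of the Burau representation at $t=-1$. We prove that it is of type $FP_k$ when the number of strands is at least $60k+19$. In particular, the hyperelliptic Torelli group of genus $g$ is of type $FP_k$ for $g\ge 30k+9$. Since that group is not of type $FP_{g-1}$, its homological finiteness length grows linearly with the genus.

## 1. Introduction

Setting $t=-1$ in the Burau representation gives a homomorphism $\rho\colon B_n\to GL_n(\mathbb Z)$. The kernel of its reduction modulo $m$ is the level $m$ braid group. Arnol'd [Ar] identified the level two group with the pure braid group $PB_n$. Brendle and Margalit [BM] identified the level four group with the subgroup generated by squares of pure braids. All of these groups have finite index, so they inherit the finiteness properties of $B_n$. This is not so for their intersection, the *braid Torelli group*
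$$\mathcal{BI}_n=\ker\rho .$$

The group $\mathcal{BI}_{2g+1}$ is a central extension by $\mathbb Z$ of the *hyperelliptic Torelli group* $\mathcal{SI}_g$. The latter is the fundamental group of a component of the branch locus of the period map. Hain [Ha] asked about the finiteness properties of this locus, and Margalit [Ma, Section 3] asked whether $\mathcal{BI}_n$ is finitely generated.

A module is of type $FP_k$ if it has a free resolution that is finitely generated in degrees at most $k$. A group is of type $FP_k$ if its trivial module $\mathbb Z$ is. Type $FP_1$ is finite generation.

**Main Theorem.** *Let $k\ge1$. The group $\mathcal{BI}_n$ is of type $FP_k$ for $n\ge 60k+19$, and the group $\mathcal{SI}_g$ is of type $FP_k$ for $g\ge 30k+9$.*

Brendle, Childers and Margalit [BCM] showed that $H_{g-1}(\mathcal{SI}_g;\mathbb Z)$ is infinitely generated for $g\geq 2$. So the range in the Main Theorem has the best possible order of growth.

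**Corollary 1.1.** *For $g\ge9$, the largest $k$ for which $\mathcal{SI}_g$ is of type $FP_k$ satisfies*
$$\lfloor (g-9)/30\rfloor\le k\le g-2 .$$

The theorem is homological, and we do not prove finite presentability. We also do not determine the slope; the natural guess is that the upper bound is exact.

The proof is an induction on $k$ in which each degree costs a bounded number of strands. Section 3 gives a criterion that reduces finiteness to a condition on transvections, and Section 4 constructs the complexes we need. Section 5 compares $\mathcal{BI}_{2g}$ with $\mathcal{BI}_{2g-1}$; this is where a degree is gained. Section 6 treats $\mathcal{BI}_{2g+1}$ and completes the proof.

*Related results.* Mess [Me] proved that $\mathcal{SI}_2$ is free of infinite rank. Brendle, Margalit and Putman [BMP] found an infinite generating set of $\mathcal{BI}_n$, and Spiridonov [Sp] studied $H_2(\mathcal{SI}_3)$.

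The closest earlier work is Gaifullin's theorem [Ga] that the ordinary Torelli group has finitely generated homology in degrees at most $g-2$. We borrow his idea of combining control of transvections with Tavgen's bounded generation theorem [Ta]. He controls transvections using disjoint homologous curves, which are not available in the hyperelliptic setting. The use of arithmetic symmetry on sets of characters goes back to Dimca–Papadima [DP], Ershov–He [EH] and Church–Ershov–Putman [CEP]. The use of central elements in cell stabilizers follows Meier–Meinert–VanWyk [MMV].

## 2. The Burau representation and Novikov homology

### 2.1. The Burau representation

The double cover of a disk with $2g+1$ marked points is a surface of genus $g$. Let $H$ be its first homology, with intersection form $\langle\,,\rangle$. We regard $\rho$ as the action on $H$. The subgroup $B_{2g}$ fixes the class $c$ of a lift of its boundary curve, and $\mathcal{BI}_{n}=B_n\cap\mathcal{BI}_{n+1}$.

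Write $T_v$ for the transvection along $v$. A curve or disk is *even* if it encloses an even number of marked points. The lifts of an even curve have classes $\pm v$, and the twist about the curve maps to $T_v^2$.

**Theorem 2.1** (A'Campo [AC]; Brendle–Margalit [BM, Theorem 3.3]). *For $g\ge3$, the image of $PB_{2g+1}$ is the level two subgroup $Sp(H)[2]$. The image of $PB_{2g}$ is the stabilizer of $c$ in $Sp(H)[2]$.*

The group $Sp(H)[2]$ acts transitively on partial symplectic bases with a given reduction modulo 2 [BMP, Corollary 3.11].

Let $G_g$ be the group of hyperelliptic mapping classes of the closed surface that fix every branch point. Taking any one branch point as the outside of the disk presents $G_g$ as the quotient of $PB_{2g+1}$ by a central $\mathbb Z$. The kernel of $\rho$ on $G_g$ is $\mathcal{SI}_g$.

### 2.2. Novikov homology

Let $\chi\colon G\to\mathbb R$ be a nonzero homomorphism. The *Novikov ring* $A_\chi$ consists of the formal integer combinations of elements of $G$ that have finitely many terms below each value of $\chi$. The *valuation* of such a sum is the least value of $\chi$ on its terms.

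A $G$-module, or a nonnegative complex $C$ of $G$-modules, is *$k$-acyclic at $\chi$* if $\operatorname{Tor}^G_j(A_\chi,C)=0$ for $j\le k$. The same vanishing then holds with any $A_\chi$-module in place of $A_\chi$. We call $G$ itself $k$-acyclic when $\mathbb Z$ is. A complex is of type $FP_k$ if it is quasi-isomorphic to a free complex that is finitely generated in degrees at most $k$.

**Theorem 2.2** (Bieri–Renz [BR]; see [FGS] for complexes and Novikov rings). *Let $C$ be of type $FP_k$ over $G$, and let $G/K$ be a finitely generated abelian group.*

1. *The set of characters of $G/K$ at which $C$ is $k$-acyclic is open.*
2. *$C$ is of type $FP_k$ over $K$ if and only if it is $k$-acyclic at every nonzero character of $G/K$.*
3. *A module is $k$-acyclic at $\chi$ if some free resolution, finitely generated in degrees at most $k$, has a chain endomorphism over the identity that raises valuations in those degrees.*

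The sources assume that $G$ is finitely generated. This is harmless, since each assertion involves only finitely many matrices over $\mathbb ZG$. The Hochschild–Serre spectral sequence gives the following.

**Lemma 2.3.** *Let $G_0$ be subnormal in $G$ and $(k-1)$-acyclic at $\chi|_{G_0}\neq0$. Then $G$ is $(k-1)$-acyclic at $\chi$, and $H_k(G_0;A_\chi)\to H_k(G;A_\chi)$ is onto. In particular, if $K$ is of type $FP_{k}$ and $G/K$ is finitely generated nilpotent, then $G$ is $k$-acyclic at every nonzero character of $G/K$.*

Call a character of $\mathbb Z^{2h}$ *generic* if it is injective.

**Lemma 2.4.** *Let $Z$ be a nonempty closed set of directions in $\operatorname{Hom}(\mathbb Z^{2h},\mathbb R)$ that is invariant under a finite-index subgroup of $Sp_{2h}(\mathbb Z)$. Then $Z$ contains a generic character.*

*Proof.* Suppose $\eta\in Z$ and $\eta(v)\ne0$. The images of $\eta$ under large powers of $T_v^{\pm1}$ tend to the directions $\pm\langle\,\cdot\,,v\rangle$. These directions are dense. ∎

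### 2.3. Adequate complexes

A simplicial $G$-complex $X$ is *$k$-adequate* if there is an augmentation-preserving $G$-chain map from a free resolution of $\mathbb Z$ to $C_*(X)$, defined in degrees at most $k$. In that case, for every module $A$ and every $j\le k$:

- the map $H_j^G(X;A)\to H_j(G;A)$ is onto;
- the map $H^j(G;A)\to H^j_G(X;A)$ is injective.

A $(k-1)$-acyclic complex is $k$-adequate, and adequacy is preserved by restriction along homomorphisms. The next lemma is a general position argument in the spirit of Fox–Neuwirth [FN].

**Lemma 2.5.** *The following are $k$-adequate for the pure braid group of $n$ points in the plane, modulo its center.*

1. *The complex of systems of disjoint arcs that join distinct members of a given set of $k+1$ marked points to $\infty$.*
2. *For even $n\ge2(m+k+1)$, the poset of partitions of the marked points into $e$ disjoint even disks with $m+1\le e\le m+k+1$, ordered by refinement.*
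3. *Given a set of at least $10B-1$ marked points, the poset of systems of at least $B-k$ disjoint arcs, each passing through nine of the given points and no other marked point.*

*Proof.* The center of $PB_n$ is a direct factor. So we may map the $k$-skeleton of a classifying space to the configuration space. By general position, the map can be made to miss any given semialgebraic set of codimension greater than $k$.

For (1), draw a ray straight down from each given point, and discard a ray if it hits a marked point.

For (2), order the points by real part. Cut the plane vertically in the gaps after the 2nd, 4th, …, $2(m+k)$th points, and discard a cut if its gap has width zero.

For (3), order the given points by real part, and form $B$ runs of nine separated by single points. Join the points of each run by segments. Discard a run if one of its points has the same real part as another given point, or if its path hits another marked point.

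In each case the discards are independent conditions of codimension one, so at most $k$ occur at any configuration. Whatever is kept persists under small perturbations. After subdivision, this defines the required equivariant map on the universal cover. ∎

## 3. A finiteness criterion

Let $\rho\colon G\to\Gamma$ be a surjection with kernel $N$, and let $k\ge0$. Let $M$ be a $G$-module of type $FP_{k-1}$ over $N$. Choose an exact sequence
$$0\to K\to F_{k-1}\to\cdots\to F_0\to M\to0$$
in which each $F_i$ is a finitely generated free $N$-module. For $k=0$ this means $K=M$. Then $M$ is of type $FP_k$ over $N$ exactly when $K$ is finitely generated. In this section, submodules are $N$-submodules.

**Operators.** The action of $f\in G$ on $M$ lifts to a chain map that is semilinear for conjugation by $f$. We call its restriction to $K$ an *operator* over $\rho(f)$.

Suppose $\phi$ and $\phi'$ are operators obtained from $f$ and $f'$, with $\rho(f)=\rho(f')$. Write $\phi\equiv_L\phi'$ if $\phi-ff'^{-1}\phi'$ has image in the submodule $L$. A chain homotopy shows that this holds for some finitely generated $L$. Moreover,
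$$\phi\equiv_L\phi'\quad\Longrightarrow\quad \phi\psi\equiv_L\phi'\psi\ \text{ and }\ \psi\phi\equiv_{\psi(L)}\psi\phi'. \tag{$*$}$$

A set of operators is *bounded* if it carries each finitely generated submodule into a single finitely generated submodule. An element $\gamma\in\Gamma$ is *tame* if the positive powers of an operator over $\gamma$ form a bounded set, and likewise for $\gamma^{-1}$. By $(*)$ this does not depend on the operators chosen. An element is tame if one of its nontrivial powers is.

**Theorem 3.1.** *Let $\Gamma$ have finite index in $Sp_{2g}(\mathbb Z)$, with $g\ge3$. Suppose that $M$ is of type $FP_k$ over $G$, and that each transvection has a tame nontrivial power in $\Gamma$. Then $M$ is of type $FP_k$ over $N$.*

We first give two ways to recognize tame elements.

**Lemma 3.2.** *Let $\gamma$ have infinite order. If $M$ is $k$-acyclic over $\rho^{-1}\langle\gamma\rangle$ at both directions of characters of $\langle\gamma\rangle$, then $\gamma$ is tame.*

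*Proof.* Let $f$ lift $\gamma$, and let $\phi$ be an operator for $f$. Let $A$ be the Novikov ring in which $f^{-1}$ has positive valuation. Take $x\in K$.

Suppose $k\ge1$. The series $\xi=\sum_{j\ge0}f^{-j}\otimes\phi^j(x)$ defines a class in $\operatorname{Tor}^N_{k-1}(A,M)$. This class vanishes exactly when all the $\phi^j(x)$ lie in one finitely generated submodule. Now $(1-f)\xi=1\otimes x$ is a boundary, and $1-f$ is injective on this Tor group by the Wang sequence. So the class vanishes.

If $k=0$, then $1\otimes x=(1-f)\xi$ for some $\xi\in A\otimes_NM$, and the coefficients of $\xi$ are the $\phi^j(x)$. In both cases the same argument applies to $\gamma^{-1}$. ∎

**Lemma 3.3.** *Let $t_1,\dots,t_s$ be tame. Suppose each $\langle t_{i+1},\dots,t_s\rangle$ is normal in $\langle t_i,\dots,t_s\rangle$ with infinite cyclic quotient. Choose operators over the $t_i^{\pm1}$. Then the words in these operators form a bounded set. Moreover, there is one finitely generated $L$ modulo which any two words with the same value are congruent. In particular, every element of $\langle t_1,\dots,t_s\rangle$ is tame.*

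*Proof.* We induct on $s$. Call a word *reduced* if it is a power of $t_1^{\pm 1}$ followed by a word in the remaining letters. By induction, reduced words form a bounded set.

Read an arbitrary word from the left. Move each new letter $t_1^{\pm1}$ leftward one place at a time, cancelling it if possible. Each step applies one of finitely many relations after a reduced prefix. By $(*)$, all the steps hold modulo one finitely generated submodule. Finally, two reduced words with the same value are congruent by induction. ∎

*Proof of Theorem 3.1.* Put $\Lambda=Sp_{2g}(\mathbb Z)$, and choose coset representatives $\lambda_i$ for $\Lambda/\Gamma$. Replace $K$ by a direct sum of copies $K_i$, one for each coset. An operator over $\lambda\in\Lambda$ is now a map that, whenever $\lambda\lambda_i=\lambda_j\gamma$, carries $K_i$ to $K_j$ by an operator over $\gamma$. The definitions above and Lemma 3.3 apply unchanged, and all transvections in $\Lambda$ are tame.

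Choose an operator over each root element $x_\alpha(\pm1)$, and call these operators *letters*. A *syllable* is a power of a letter. We identify a word with its composite operator.

**Step 1: Steinberg relations.** A short root element lies in a free abelian group generated by three transvections, so it is tame. Hence words with a bounded number of syllables form a bounded set.

Every Steinberg relation lives in the unipotent subgroup of some system of positive roots. By Lemma 3.3, all Steinberg relations, with all integer parameters, hold modulo one finitely generated submodule.

**Step 2: short loops are central.** A *loop* is a word whose value is $1$. Fix $\ell$. We claim there is a finitely generated $L$ such that $a\mathsf c\equiv_L\mathsf ca$ for every letter $a$ and every loop $\mathsf c$ with at most $\ell$ syllables.

Fix a sequence of $\ell$ roots, and let $\mathcal I$ be the set of loops with this sequence of roots. Together these loops define one element of the Steinberg group of the ring $\mathbb Z^{\mathcal I}$, and this element has trivial image in $Sp_{2g}(\mathbb Z^{\mathcal I})$. Lavrenov [La] proved that such elements are central, for every commutative ring and all $g\ge3$.

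So a single finite sequence of Steinberg relations transforms $a\mathsf c$ into $\mathsf ca$ for all $\mathsf c\in\mathcal I$ at once. The intermediate words have boundedly many syllables. The claim follows from Step 1 and $(*)$.

**Step 3: generation by translates.** We claim there is a finitely generated $L_0$ whose images under all words generate $K$. It suffices to treat one summand. For this we use words that represent a finite symmetric generating set of its stabilizer, which we identify with $\Gamma$.

Let $K'$ be generated by the images of a finitely generated $L_0$ under products of these words. The group $\Gamma$ is finitely presented. So once $L_0$ is large enough, its relators act on $K/K'$ as the corresponding elements of $N$, and $K/K'$ is a $G$-module. As $L_0$ grows, these modules form a direct system with limit zero.

The projection $K\to K/K'$ defines a $\Gamma$-invariant class in $\operatorname{Ext}^k_N(M,K/K')$. Take the direct limit of the spectral sequences
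$$H^p\big(\Gamma;\operatorname{Ext}^q_N(M,K/K')\big)\Longrightarrow\operatorname{Ext}^{p+q}_G(M,K/K').$$
The rows $q<k$ vanish in the limit, because $M$ is of type $FP_{k-1}$ over $N$ and $\Gamma$ is of type $FP_\infty$. The abutment vanishes in degree $k$, because $M$ is of type $FP_k$ over $G$.

Hence our class is zero for some $L_0$. This means that the projection extends to $F_{k-1}$, so $K/K'$ is finitely generated. Enlarging $L_0$ proves the claim.

**Step 4: induction on length.** Let $L_j$ be generated by the images of $L_0$ under words of length at most $j$. These submodules are finitely generated and exhaust $K$.

By Tavgen's theorem [Ta], there is an $\ell$ such that each $\lambda\in\Lambda$ is the value of a word $s(\lambda)$ with at most $\ell$ syllables. We take $s(1)$ to be empty. For a letter $a$, define the loop
$$\mathsf c(\lambda,a)=s(\lambda)\,a\,s(\lambda a)^{-1}.$$
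By Steps 1–3 there is an $r$ such that the following hold for all $\lambda$ and all letters $a,a'$:
$$s(\lambda)(L_0)\subseteq L_r,\qquad s(\lambda)a\equiv_{L_r}\mathsf c(\lambda,a)\,s(\lambda a),\qquad a'\mathsf c(\lambda,a)\equiv_{L_r}\mathsf c(\lambda,a)\,a'.$$
Choose $R\ge r$ so that $\mathsf c(\lambda,a)\equiv_{L_R}1$ for the finitely many $\lambda$ of length at most $r$.

Suppose $L_j\subseteq L_R$ for some $j\ge R$. Write a word of length $j+1$ as $\mathsf u\mathsf v$, where $\mathsf v$ has length $r+1$. Every prefix of $\mathsf u$ carries $L_r$ into $L_j\subseteq L_R$. So we may move each of the finitely many loops $\mathsf c$ above to the left, one letter at a time:
$$\mathsf u\mathsf c\equiv_{L_R}\mathsf c\mathsf u\equiv_{L_R}\mathsf u .$$
Reading $\mathsf v$ from the left now gives $\mathsf u\mathsf v\equiv_{L_R}\mathsf u\,s(\lambda)$, where $\lambda$ is the value of $\mathsf v$. Also $\mathsf u\,s(\lambda)(L_0)\subseteq\mathsf u(L_r)\subseteq L_R$.

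Thus $L_{j+1}\subseteq L_R$. By induction, $K=L_R$. ∎

## 4. Tethers with prescribed labels

Consider the disk with $2g+1$ marked points and a base point on its boundary. A *tether* is an embedded arc from the base point to a marked point. In the closed double cover it lifts to a closed curve. Fixing a sheet over the base point orients this curve and gives it a class $b\in H$. Modulo 2, this class depends only on the endpoint.

Consider $p+1$ tethers with distinct endpoints, disjoint except at the base point, with classes $b_0,\dots,b_p$. Their stabilizer in $PB_{2g+1}$ is $PB_{2g-p}$. The homology of their complement is $\langle b_0,\dots,b_p\rangle^\perp$.

Let $\ell\colon H\to\mathbb Z^r$ be a surjection. The *label* of a tether is $\ell(b)$. The labels are recorded by a monodromy action of the fundamental group of the punctured disk on $\mathbb Z^r$. In this action, the loop along a tether acts as the reflection $x\mapsto2\ell(b)-x$.

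Let $\mathcal T(\ell,\ell_0)$ be the complex of systems of tethers as above that satisfy two conditions:

- every tether has label $\ell_0$;
- $\ell$ maps $\langle b_0,\dots,b_p\rangle^\perp$ onto $\mathbb Z^r$.

**Proposition 4.1.** *Let $r\le2$ and $g\ge30k+9$. Suppose at least $g$ marked points have tethers with label congruent to $\ell_0$ modulo 2. Then $\mathcal T(\ell,\ell_0)$ is $k$-adequate for the stabilizer of $\ell$ in $PB_{2g+1}$.*

*Proof.* Call these marked points *eligible*.

**Slits.** Consider a disk that contains nine eligible points and no other marked points. Its homology $W$ has genus 4. The restriction of $\ell$ to $W$ is given by pairing with vectors in a primitive sublattice $Y$ of rank at most 2.

By pigeonhole, three of the nine points are joined by two successive arcs whose classes are orthogonal to $Y$ modulo 2. These two classes modulo 2 lift to a symplectic pair in $Y^\perp$. To see this, note that $Y^\perp$ has a hyperbolic plane as a summand. Adjusting the component in that plane gives a lift of the first class that pairs onto $\mathbb Z$ with $Y^\perp$. The second lift can then be corrected by an even vector.

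By Theorem 2.1, we may therefore choose the two arcs so that their classes lie in $\ker\ell$. Call the first arc a *slit*. The monodromy around a slit is trivial. Deleting a slit does not change the monodromy group, because the third point gives the same reflection.

Apply Lemma 2.5(3) with $B=3k+1$, and choose a slit near each arc, equivariantly under the stabilizer of $\ell$. We obtain a $k$-adequate poset of systems of at least $2k+1$ disjoint slits. Deleting all the slits of a system does not change the monodromy group.

**Tethering the slits.** For a chain $\sigma_0\subset\dots\subset\sigma_p$ of systems, consider the systems of tethers with label $\ell_0$ that end at chosen tips of distinct slits of $\sigma_0$ and otherwise avoid $\sigma_p$. They form a subcomplex of $\mathcal T(\ell,\ell_0)$, and this subcomplex grows when we pass to a subchain. By the spectral sequence of this diagram, it suffices to show that these subcomplexes are $(k-1)$-acyclic.

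We prove that such a complex with at least $2j+3$ target slits has $\widetilde H_j=0$. The argument adapts a surgery argument of Hatcher–Wahl [HW]. For the induction, we allow the tethers to be required to avoid an obstacle. An obstacle is a union of tethers to other slits and of bigons that contain only slits. Obstacles do not change the monodromy group.

First take $j=-1$. The monodromy group contains all translations by $2\mathbb Z^r$. Pushing a slit along a suitable loop therefore turns any tether to it into a tether with label $\ell_0$.

Now let $z$ be a $j$-cycle. Fix a target slit $q$ and a vertex $\beta$ ending on $q$. The link of any vertex is $(j-1)$-acyclic by induction. So we may assume that no vertex of $z$ ends on $q$.

Put the vertices of $z$ in minimal position with each other and with $\beta$. Let $\alpha$ be the vertex that crosses $\beta$ closest to $q$. Push this crossing across $q$ to obtain a tether $\alpha'$, which has the same label as $\alpha$.

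The link of $\alpha$ in $z$ is a $(j-1)$-cycle of tethers that avoid the bigon $\alpha\cup\alpha'$. By induction, with two fewer targets, it bounds a chain of such tethers. Hence replacing $\alpha$ by $\alpha'$ does not change the class of $z$. After finitely many steps $z$ lies in the star of $\beta$, so it bounds. ∎

## 5. An even number of strands

The goal of this section is the following theorem.

**Theorem 5.1.** *Let $k\ge1$, and let $n\ge20k+6$ be even. Suppose $\mathcal{BI}_{n-1}$ is of type $FP_{k-1}$.*

1. *The module $M_0=\ker\big(\mathbb Z[\mathcal{BI}_n/\mathcal{BI}_{n-1}]\to\mathbb Z\big)$ is of type $FP_{k-1}$ over $\mathcal{BI}_n$.*
2. *Suppose $f\in PB_n$ acts trivially on $c^\perp/c$ and $\rho(f)\notin\langle T_c\rangle$. Then $\mathcal{BI}_n\rtimes\langle f\rangle$ is $k$-acyclic at both directions of characters of $\langle f\rangle$.*

**Setup.** Write $n=2h+2$ and $H'=c^\perp/c$. Let $G$ be $PB_n$ modulo its center, and let $\bar\rho$ be its action on $H'$. Filling in the outside of the disk gives an exact sequence
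$$1\to\Pi\to G\to G_h\to1 .$$
Here $\Pi$ is a finitely generated free group, of index two in the point pushing subgroup.

Choose $c^*$ with $\langle c^*,c\rangle=1$, and set $\omega(f)=\rho(f)c^*-c^*\in H'$. Then
$$\omega(ff')=\omega(f)+\bar\rho(f)\,\omega(f').$$
Let $V=\ker\bar\rho$, so that $V/\Pi=\mathcal{SI}_h$. On $V$, the map $\omega$ is a homomorphism with kernel $\mathcal{BI}_n$. The group $\omega(\Pi)$ has finite index in $H'$.

Fix a generic character $\eta$ of $H'$, and let $A$ be the Novikov ring of $\eta\omega$ on $V$. Put
$$\mathcal N=A\otimes_V\mathbb ZG,\qquad\text{so that}\qquad H_*(V;A)=H_*(G;\mathcal N).$$
A term $f\in G$ has *position* $\bar\rho(f)$ and *height* $\eta\omega(f)$. Valuations in $\mathcal N$ refer to height. Right multiplication by a fixed element changes the height of a term at position $\gamma$ by $O(\|\eta\circ\gamma\|)$.

**Families.** For an isotropic summand $I\subset H'$ of rank less than $h$, let $P_I$ be the free abelian group of elements of $\bar\rho(G)$ that fix $I^\perp$ pointwise. A *family* is a sequence $(a_w)_{w\ge1}$ in $\mathcal N$ with the following properties:

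- all positions in all the $a_w$ lie in one finite union of cosets $\gamma P_I$;
- the positions in $a_w$ have norm $O(w)$;
- the valuation of $a_w$ is at least $-O(w)$.

A family is *high* if the valuation of $a_w$ is at least $\kappa w^2-O(1)$ for some $\kappa>0$.

Families form a right $G$-module $\mathcal F$, which contains $\mathcal N$ as the constant families. Let $\mathcal F^+$ be the submodule of high families. Let $\mathcal F_0^+\subset\mathcal F^+$ consist of the high families that use only finitely many positions altogether.

The plan is to raise a cycle to height about $w^2$ while moving its position by $O(w)$. We then return it to a bounded position at a cost of $o(w^2)$ in height.

**Lemma 5.2.** *For $j\le k$, the map $H_j(G;\mathcal N)\to H_j(G;\mathcal F/\mathcal F^+)$ is zero.*

*Proof.* Let $X$ be the order complex of the poset in Lemma 2.5(2), with $m=9k+1$. For a simplex $\sigma$, let $I_\sigma\subset H'$ be spanned by the classes of the disks in its coarsest partition. The rank of $I_\sigma$ is at most $m+k<h$.

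Let $\mathcal F_\sigma$ and $\mathcal F^+_\sigma$ consist of the families, respectively high families, supported on finitely many cosets $\gamma P_{I_\sigma}$. These modules grow when we pass to faces. So the quotients $\mathcal F_\sigma/\mathcal F_\sigma^+$ form an equivariant coefficient system on $X$.

Since $X$ is adequate, it suffices to show that $H_j(G_\sigma;\mathcal F_\sigma/\mathcal F^+_\sigma)=0$ for $j\le k$. We may replace $G_\sigma$ by its normal subgroup $\mathcal P$ of elements supported outside the disks of the coarsest partition. We may also restrict to the positions in a single coset $\gamma\bar\rho(\mathcal P)$.

**Coordinates.** Let the disks have classes $u_1,\dots,u_e$. View the region outside them as a disk with holes, bounded by the last disk. The holes are numbered $0,1,\dots,e-1$, where $0$ is the outside of the original disk.

Linking numbers and framings give homomorphisms $x_{ij}\colon\mathcal P\to\mathbb Z$. Write $x=(x_{ij})_{1\le i\le j<e}$. The matrix $\bar\rho(p)$ is an injective affine function of $x(p)$.

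Multiplication by $p$ changes heights on our coset by $\chi(p)$ plus a linear function of $x(p)$, where
$$\chi=\sum_{i=1}^{e-1}\eta_i\,x_{0i},\qquad \eta_i=\pm2\,\eta(\gamma u_i).$$
Thus each term has coordinates $(\chi,x)$, and its height is $\chi+O(|x|)$. Because $\eta$ is generic, no nonempty sum of distinct $\eta_i$ vanishes.

**Moves.** We use finitely many *moves*. Each move consists of a $k$-adequate cocompact $\mathcal P$-complex and an equivariant choice of a central element $z_\tau$ in the stabilizer of each simplex $\tau$. We always multiply $z_\tau$ by boundary twists so that its framings $x_{ii}$ vanish.

*Type I.* Choose a set $S\subset\{1,\dots,e-1\}$ of size $k+1$. Use the complex of arcs from hole $0$ to the holes in $S$, as in Lemma 2.5(1). Let $z_\tau$ be the twist about the curve enclosing the arcs of $\tau$ and their holes, inverted if necessary so that $\chi(z_\tau)>0$. It changes $x_{ij}$ only when $i,j\in S$.

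*Type II.* Choose $4k+1$ disjoint pairs $\{i,j\}\subset\{1,\dots,e-1\}$ and a sign $\epsilon_{ij}$ for each pair. Use the complex of disjoint arcs that join the two holes of a pair. This complex is $(k-1)$-connected by [BFMWZ, Section 3], where it is shown that the matching arc complex of a subgraph of a linear graph with $d$ edges is $(\lfloor(d-1)/4\rfloor-1)$-connected. Let $z_\tau$ be the product of the twists about the arcs of $\tau$, with exponents $-\epsilon_{ij}$. It has $\chi=0$, and it changes only the $x_{ij}$ of the chosen pairs.

Let $C$ be a free resolution of $\mathbb Z$ over $\mathcal P$, finitely generated in each degree. We claim that for each move and each integer $a\geq1$ there is an equivariant map $\mathsf h\colon C_j\to C_{j+1}$, for $j\le k$, with two properties.

- Every displacement of $(\chi,x)$ produced by $\mathsf h$ is within $C_0$ of a sum $\sum t_\tau\,(\chi,x)(z_\tau)$ with $t_\tau\ge0$ and $\sum t_\tau\le(k+1)a$.
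- The same holds for $1-\partial\mathsf h-\mathsf h\partial$, with the additional condition $\sum t_\tau\ge a$.

The constant $C_0$ does not depend on $a$.

To prove the claim, let $E$ be the equivariant chain complex of the move. It is filtered by the dimension of $\tau$, and its columns are induced from finite type resolutions for the stabilizers. On each column, $z_\tau$ is chain homotopic to the identity. Telescoping gives a homotopy $\mathsf h_1$ between the identity and $z_\tau^a$.

The map $1-\partial\mathsf h_1-\mathsf h_1\partial$ equals $z_\tau^a$ plus terms that lower the filtration. So in degrees at most $k$, every term of its $(k+1)$st power contains a factor $z_\tau^a$. Adequacy gives fixed chain maps $C\to E\to C$ whose composite is homotopic to the identity in degrees at most $k$. Transferring along these maps proves the claim.

**Raising a chain.** Take $w$ large, and let $a=\lfloor\theta w\rfloor$ for a small constant $\theta>0$. We specify when a move is *allowed* at $x$.

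- A move of type I is allowed if $|x_{ij}|\le2w$ for all distinct $i,j\in S$.
- A move of type II is allowed if $\epsilon_{ij}x_{ij}\ge w/2$ for all of its pairs.

Let $\pi$ be the projection onto the terms at which a move is allowed. To *perform* the move is to apply the chain map $1-\partial\mathsf h\pi-\mathsf h\pi\partial$. A *round* consists of performing every move once. Choose $\theta$ so that a round changes each coordinate of $x$ by at most $w/4$.

Follow one term through a round. At the start, consider the pairs $i<j$ with $|x_{ij}|\ge w$. Either $4k+1$ of these pairs are disjoint, or a maximal disjoint collection covers at most $8k$ indices. In the second case, since $e-1\ge9k+1$, some set of $k+1$ indices contains none of these pairs. In both cases, some move is allowed at the term and at all of its faces when that move's turn comes. That move displaces the term with $\sum t_\tau\ge a$.

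Set
$$\Psi=\alpha\chi-\sum_{i<j}|x_{ij}|,$$
where the constant $\alpha$ is so large that each $z_\tau$ of type I increases $\Psi$ by at least 1. Every move increases $\Psi$ by at least $\sum t_\tau-O(1)$. So every round increases $\Psi$ by at least $a-O(1)$. Moreover, in one round $\chi$ decreases by at most $O(1)$, and $\max(3w,|x_{ij}|)$ increases by at most $O(1)$.

Now perform $w$ rounds on terms with $|x|=O(w)$. The resulting chain map raises height by at least $\kappa w^2$ for some $\kappa>0$. It is homotopic to the identity by a homotopy that lowers height by at most $O(w)$. Both maps keep $|x|=O(w)$.

Apply this for each $w$ to a cycle with coefficients in $\mathcal F_\sigma/\mathcal F_\sigma^+$. The image of the cycle is high, and so is the homotopy applied to its boundary. Hence the cycle is null-homologous. ∎

**Lemma 5.3.** *For $j\le k$, we have $H_j(G;\mathcal F^+/\mathcal F_0^+)=0$.*

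*Proof.* For a subgroup $P$ of some $P_I$, let $\mathcal F^+[P]$ be the $G$-module of high families supported on finitely many cosets $P\gamma$. These modules have sum $\mathcal F^+$, and $\mathcal F^+[1]=\mathcal F_0^+$. Intersection distributes over their sums, and
$$\mathcal F^+[P]\cap\mathcal F^+[P']=\mathcal F^+[P\cap P'].$$
By Mayer–Vietoris and induction on rank, it suffices to treat $\mathcal F^+[P]/\mathcal F^+[P']$, where $P=P'\times\langle t\rangle$.

This quotient is induced from a module $Q_+\oplus Q_-$ over $\bar\rho^{-1}(P)$. Here $Q_\pm$ consists of the high families on the half of $P$ where the exponent of $t$ has the given sign, modulo those on which this exponent is bounded. By symmetry we consider only $Q_+$.

At each position, some generator $z$ of $\Pi$ or its inverse raises height. So $1-z$ is invertible there, with no loss of height. Hence $H_0(\Pi;Q_+)=0$.

Put $\mathbb W=H_1(\Pi;Q_+)$, which is a subgroup of a finite power of $Q_+$. By the Hochschild–Serre and Wang sequences, it suffices to prove that $1-t$ acts on $H_j(\mathcal{SI}_h;\mathbb W)$ surjectively for $j\le k-1$ and injectively for $j\le k-2$.

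Compute this homology with a resolution that is finitely generated in degrees at most $k-1$. In these degrees each element of $G_h$ acts by a chain map given by a finite matrix over $\mathbb ZG$. At position $\gamma$, this map loses height $O(\|\eta\circ\gamma\|)$.

Since $I^\perp\ne I$, a finite-index subgroup of $P_I$ lies in the commutator subgroup of a two-step nilpotent subgroup of $\bar\rho(G)$ that fixes $I$ pointwise. So there is a $d\ge1$ such that, for every $b$, the element $t^{-db^2}$ is a word of length $O(b)$ in a fixed finite set of elements fixing $I$. Let $\psi$ be the corresponding composite of chain maps.

For $p\in P$ of norm $O(w)$, we have $\eta\circ p=\eta+\langle y,\cdot\,\rangle$ with $y\in I\otimes\mathbb R$ and $|y|=O(w)$. Every prefix of our word fixes $y$. So $\psi$ loses height at most $O(bw)+O_b(1)$.

After $O(w/b^2)+1$ applications of $\psi$, every term has left the positive half of $P$. Therefore the geometric series $\sum_i\psi^i$, truncated to that half, loses height at most
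$$O(w^2/b)+O_b(w).$$
Given a chain with high coefficients, choose $b$ so that the first term is small compared with its constant $\kappa$. The series applied to that chain is then still high. For a cycle, this shows that its class is in the image of $1-t^{-db^2}$, and hence of $1-t$.

For injectivity, suppose $(1-t)y$ is a boundary. Then $(1-\psi)y=\partial y'$, where $y'$ is obtained from fixed chains with a loss of $O_b(w)$. For large $b$, the series applied to $y'$ is a high chain with boundary $y$. ∎

*Proof of Theorem 5.1.* Let $F$ be a free resolution of $\mathbb Z$ over $\mathcal{SI}_h$, finitely generated in degrees less than $k$. For any nonzero $\eta$ we have $H_0(\Pi;A)=0$, and $\mathbb V=H_1(\Pi;A)$ is a finitely generated projective $A$-module. Hence
$$H_j(V;A)=H_{j-1}(\mathbb V\otimes F).$$
In particular, the first nonzero group $H_j(V;A)$ with $j\le k$, if there is one, is finitely generated over $A$.

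**Generic characters.** Let $\eta$ be generic. Suppose that such a first nonzero group exists, and let $y_1,\dots,y_s$ generate it. Let $C$ be a free resolution over $G$, finitely generated in each degree.

By Lemmas 5.2 and 5.3, the constant family $y_i$ is homologous to a cycle with coefficients in $\mathcal F_0^+$. Evaluate this at each $w$. We find that $y_i$ has representatives of arbitrarily large valuation, all in one finitely generated free submodule of $A\otimes_VC_j$.

The lower homology vanishes, so the cycles are a direct summand of $A\otimes_VC_j$. Hence there is an $A$-linear map $A\otimes_VC_j\to A^s$ that expresses the class of each cycle in terms of the $y_i$. On our finitely generated submodule, this map loses a bounded amount of valuation.

So $y=Ey$, where $y$ is the column of the $y_i$ and $E$ is a matrix of positive valuation. Since $1-E$ is invertible, all the $y_i$ vanish. This is a contradiction, so $V$ is $k$-acyclic at every generic character.

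**All characters.** Let $F'$ range over the finitely generated based subcomplexes of $F$ that contain all degrees less than $k$. Each $F'$ is of type $FP_\infty$ over $V$, and its $j$th Novikov homology group is $H_{j-1}(\mathbb V\otimes F')$. So $V$ is $k$-acyclic at $\eta$ if and only if some $F'$ is, and in that case every larger $F'$ is too.

By Theorem 2.2(1), the set of such $\eta$ is open. It is invariant under $G$, so by Lemma 2.4 it contains every nonzero $\eta$. By compactness and Theorem 2.2(2), every sufficiently large $F'$ is of type $FP_k$ over $\mathcal{BI}_n$.

It follows that every large $F'$ is $k$-acyclic over $\mathcal{BI}_n\rtimes\langle f\rangle$. Taking the direct limit gives (2).

For (1), consider the exact sequence
$$0\to M_0\otimes F'\to\mathbb Z[\mathcal{BI}_n/\mathcal{BI}_{n-1}]\otimes F'\to F'\to0 .$$
The middle term is of type $FP_\infty$, so $M_0\otimes F'$ is of type $FP_{k-1}$. Since $F/F'$ is concentrated in degrees at least $k$, the module $M_0$ is also of type $FP_{k-1}$. ∎

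## 6. An odd number of strands

Fix $k\ge1$ and $g\ge30k+9$, and assume the Main Theorem in all lower degrees. Then Theorem 5.1 applies with $n=2g$. Also, $\mathcal{BI}_{2g-p}$ is of type $FP_{k-p}$ for $1\le p\le k$.

Write $G=G_g$ and $N=\mathcal{SI}_g$. Let $\alpha$ be an arc joining two branch points, and let $u\in H$ be the class of its lift. We use the following groups:

- $G^u$ is the stabilizer of $u$;
- $G_\alpha\cong PB_{2g}$ is the stabilizer of $\alpha$ in $G^u$;
- $U$ is the kernel of the action of $G^u$ on $u^\perp/u$;
- $Z=\rho^{-1}\langle T_u^2\rangle$.

The quotient $U/N$ is a Heisenberg group with center $Z/N$. By Theorem 2.1, we have $G^u=NG_\alpha$. So $N$ acts transitively on the arcs of class $\pm u$. Put
$$M=\ker\big(\mathbb Z[G^u/G_\alpha]\to\mathbb Z\big).$$
By induction, $M$ is of type $FP_{k-2}$ over $N$, and hence over $U$.

To use tethers, we choose a branch point and pass to the central extension $PB_{2g+1}$ of $G$. This does not affect finiteness properties. In each use below the Novikov homology vanishes in degrees less than $k$. So by the Gysin sequence, classes of degree $k$ lift to the extension.

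**Lemma 6.1.** *The group $G^u$ is of type $FP_k$. Hence $M$ is of type $FP_{k-1}$ over $G^u$.*

*Proof.* Take an endpoint of $\alpha$ as the outside of the disk. Let $\ell=\langle u,\cdot\,\rangle$, and consider the complex $\mathcal T(\ell,1)$. It is $k$-adequate by Proposition 4.1.

For a $p$-simplex, the vectors $u,b_0,\dots,b_p$ span a primitive sublattice with a prescribed Gram matrix. By Witt's extension theorem and Theorem 2.1, there are finitely many orbits of $p$-simplices for each $p\le k$. For $p\ge1$, the stabilizer of a $p$-simplex is an extension of an arithmetic group by $\mathcal{BI}_{2g-p}$. So it is of type $FP_{k-p}$.

Now let $\beta$ be a vertex. By Theorem 2.1, there is a tether $\alpha'$ of class $\pm u$ that is disjoint from $\beta$. The stabilizer of $\beta$ is $J=\mathcal{BI}_{2g}\cdot PB_{2g-1}$, where $PB_{2g-1}$ fixes both tethers. The exact sequence
$$0\to M_0\to\mathbb Z[J/PB_{2g-1}]\to\mathbb Z\to0$$
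and Theorem 5.1(1) show that $J$ is of type $FP_k$.

So in degrees at most $k$, the equivariant cohomology of $\mathcal T(\ell,1)$ sends direct systems of modules with limit zero to systems with limit zero. By adequacy, the same holds for the cohomology of the group. This property characterizes type $FP_k$ [Br]. ∎

**Lemma 6.2.** *The module $M$ is of type $FP_{k-1}$ over $U$.*

*Proof.* We apply Theorem 3.1, in degree $k-1$, to the action of $G^u$ on $u^\perp/u$. Let $v\in u^\perp$ be primitive modulo $u$, and let $U_v$ be the preimage of $\langle T_v^2\rangle\subset Sp(u^\perp/u)$. Let $A$ be the Novikov ring of either character direction of $U_v/U$.

By Lemma 3.2, it suffices to show that $M$ is $(k-1)$-acyclic over $U_v$. Both $U_v$ and $U_v\cap G_\alpha$ are $(k-1)$-acyclic, by Lemma 2.3. So it is enough to prove that
$$H_k(U_v\cap G_\alpha;A)\to H_k(U_v;A)$$
is onto. By Lemma 2.3 again, every class in the target comes from the subnormal subgroup $N_v=\rho^{-1}\langle T_v^2\rangle$.

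Use the same disk as in Lemma 6.1, and let $\ell=(\langle u,\cdot\,\rangle,\langle v,\cdot\,\rangle)$. After replacing $v$ by $v+u$ if necessary, at least $g$ marked points have labels congruent to $(1,0)$. So $\mathcal T(\ell,(1,0))$ is $k$-adequate for $N_v$.

The stabilizer of a $p$-simplex is $\mathcal{BI}_{2g-p}\rtimes\mathbb Z$, which is $(k-p)$-acyclic for $p\ge1$. Thus $H_k(N_v;A)$ is generated by classes from vertex stabilizers.

For a vertex $\beta$, choose $\alpha'$ as in Lemma 6.1. By Theorems 5.1(1) and 2.2(2), the module $M_0$ is $(k-1)$-acyclic over the stabilizer of $\beta$. So each class of degree $k$ from this stabilizer comes from the subgroup that also fixes $\alpha'$. That subgroup is $N$-conjugate into $G_\alpha$. ∎

**Lemma 6.3.** *The module $M$ is of type $FP_{k-1}$ over $Z$.*

*Proof.* Let $\lambda$ be a generic character of $U/Z$, which has finite index in $u^\perp/u$. We first show that $U$ is $k$-acyclic at $\lambda$.

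This time, take a branch point that is not on $\alpha$ as the outside of the disk. The complex $\mathcal T(\langle u,\cdot\,\rangle,0)$ is $k$-adequate for $U$.

The stabilizer of a $p$-simplex is an extension of a nilpotent group by $\mathcal{BI}_{2g-p}$. The character $\lambda$ is nonzero on it, by Theorem 2.1. So for $p\ge1$ the stabilizer is $(k-p)$-acyclic.

The stabilizer of a vertex of class $b$ contains an element $f$ whose image under $\rho$ is a nontrivial power of $T_{u+b}T_u^{-1}T_b^{-1}$. This element acts trivially on $b^\perp/b$, and $\lambda(f)\ne0$. By Theorem 5.1(2) and Lemma 2.3, the vertex stabilizer is $k$-acyclic. Hence $U$ is $k$-acyclic at $\lambda$.

Since $U\cap G_\alpha$ is $(k-1)$-acyclic, it follows that $M$ is $(k-1)$-acyclic at $\lambda$. By Lemma 6.2 and Theorem 2.2(1), the set of characters of $U/Z$ with this property is open. It is invariant under $G^u$, so by Lemma 2.4 it contains every nonzero character. Now apply Theorem 2.2(2). ∎

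**Proposition 6.4.** *The group $Z$ is $k$-acyclic at both directions of characters of $Z/N$.*

*Proof.* Let $\chi$ be a nonzero character of $Z/N$. Choose a free resolution of $M$ over $Z$ that is finitely generated in degrees at most $k-1$. Choose $f_1,f_2\in U$ with $\chi([f_1,f_2])>0$.

Conjugation by $U$ preserves $\chi$. So the actions of $f_1^{\pm1}$ and $f_2^{\pm1}$ on $M$ lift to semilinear chain maps that change valuations by a bounded amount in these degrees.

Let $z=[f_1^a,f_2^a]\in Z$. Compose these chain maps along the word $z^{-1}$, and then multiply by $z$. The result is a $Z$-linear chain map over the identity of $M$. It raises valuations by at least
$$a^2\chi([f_1,f_2])-O(a),$$
which is positive for large $a$. By Theorem 2.2(3), the module $M$ is $(k-1)$-acyclic at $\chi$.

The twist about the boundary of a neighborhood of $\alpha$ is central in $Z\cap G_\alpha$, and $\chi$ is nonzero on it. So $Z\cap G_\alpha$ is acyclic in all degrees. The exact sequence defining $M$ now gives the proposition. ∎

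*Proof of the Main Theorem.* We induct on $k$, starting from the empty condition $FP_0$. Let $g\ge30k+9$. We apply Theorem 3.1 to $\rho\colon G_g\to Sp(H)[2]$ and the trivial module. The group $G_g$ is of type $FP_\infty$, and $\mathcal{SI}_g$ is of type $FP_{k-1}$ by induction.

By Proposition 6.4 and Lemma 3.2, the element $T_u^2$ is tame whenever $u$ is the class of an arc. By Theorem 2.1, every primitive vector congruent modulo 2 to such a class is again the class of an arc.

Now let $v$ be any primitive vector. The construction of slits in Section 4 gives an arc class $u$ that lies in a hyperbolic plane orthogonal to $v$. Then $u$, $u+2v$ and $u-2v$ are all classes of arcs. The squares of their transvections generate a free abelian group of rank three. This group contains $T_v^{16}$, because
$$T_{u+2v}\,T_{u-2v}=T_u^2\,T_v^8 .$$
By Lemma 3.3, the element $T_v^{16}$ is tame.

Theorem 3.1 now shows that $\mathcal{SI}_g$ is of type $FP_k$. Hence so is its central extension $\mathcal{BI}_{2g+1}$. Finally, Theorem 5.1(1) with $n=2g+2$ shows that $\mathcal{BI}_{2g+2}$ is of type $FP_k$. Together these cover all $n\ge60k+19$. ∎
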